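\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[prop]{Remark}
\theoremstyle{definition}
\newtheorem{exam}[prop]{Example}
\numberwithin{equation}{section}

\newcommand{\bA}{{\mathbb A}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\rH}{{\mathrm H}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\N}{N}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title[Stable conjugacy in order three]{Stable conjugacy of subgroups of order three of the plane Cremona group}
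\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A subgroup of order three of the plane Cremona group is determined up to conjugacy by its fixed curve. Bogomolov and Prokhorov showed that the genus of this curve is invariant under stable conjugacy. We classify these subgroups up to stable conjugacy: two of them are stably conjugate if and only if they are conjugate, or they fix elliptic curves related by an isogeny of degree prime to three. The proof combines Brauer groups, Halphen pencils, and a rationality construction for torsors over cyclic cubic surfaces.
\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

Let $k$ be an algebraically closed field of characteristic zero and $\Cr_n$ the group of birational automorphisms of $\bP^n$ over $k$. By letting transformations act trivially on additional variables, we obtain inclusions $\Cr_2\subset\Cr_3\subset\cdots$. Finite subgroups of $\Cr_2$ can thus be compared in two ways:
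\begin{itemize}
\item {\em Conjugacy:} they are conjugate in $\Cr_2$,
\item {\em Stable conjugacy:} they are conjugate in $\Cr_n$, for some $n$.
\end{itemize}
The first relation is accessible through the birational geometry of surfaces. Its comparison with the second is an equivariant form of the Zariski cancellation problem, taken up by Bogomolov and Prokhorov \cite{BP}, \cite{Pro}. Most of the work on it concerns stable conjugacy to a linear action. There are nonlinearizable actions with this property, on del Pezzo surfaces of degree $6$ \cite{Isk}, \cite{LPR}, and of degree $4$ \cite{TZ}.

For groups of prime order $p$, the conjugacy classes have moduli. A nonlinearizable group $G$ of order $p$, acting regularly on a smooth projective rational surface $X$, fixes a unique curve $C$ of genus $\mathsf g\ge 1$, and $C$ determines the conjugacy class of $G$ \cite{dF}, \cite{Bl}. It is shown in \cite{BP} that $\rH^1(G,\Pic(X))$ is a stable invariant, and that
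\begin{equation}
\label{eqn:BP}
\rH^1(G,\Pic(X))\cong(\bZ/p)^{2\mathsf g}.
\end{equation}
This computation was extended to other groups by Shinder \cite{Sh} and by Kresch and Tschinkel \cite{KT}. The invariant is discrete, and it leaves open how much of the moduli of $C$ survives stabilization.

We answer this question for $p=3$, where $C$ can be any curve of genus $1$ or $2$.

\begin{theo}
\label{thm:main}
Two subgroups of order $3$ of $\Cr_2$ are stably conjugate if and only if
\begin{itemize}
\item[(i)] they are conjugate, or
\item[(ii)] they fix elliptic curves that are related by an isogeny of degree prime to $3$.
\end{itemize}
In case $\mathrm{(ii)}$, every generator of one subgroup is conjugate in $\Cr_9$ to every generator of the other.
\end{theo}

Thus cancellation holds in genus $2$, while in genus $1$ every stable conjugacy class contains infinitely many conjugacy classes. As an application, we obtain stable birationalities among smooth cubic hypersurfaces. For instance, the Fermat cubic threefold is stably birational to infinitely many pairwise nonbirational smooth cubic threefolds.

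The main point is the sufficiency of (ii). The groups in question act on cyclic cubic surfaces, which we twist to cubic surfaces over the field $k(a)$. An isogeny gives rise, by way of Halphen pencils, to rational maps between these surfaces that identify their Brauer groups. To turn such maps into a stable birationality, we prove that a torsor splitting the Brauer group is rational.

The use of rational torsors to produce stable birationalities goes back to \cite{BCTSSD}, and our torsor plays the role of the universal torsor of Colliot-Th\'el\`ene and Sansuc \cite{CTS}. Universal torsors with a rational point are rational for del Pezzo surfaces of degree $4$, by Tschinkel and Zhang \cite{TZ}. They can be stably irrational in degrees $1$ and $2$, by Scavia, Tschinkel, and Zhang \cite{STZ}. These results do not cover cubic surfaces, and we give a direct construction in the case at hand.

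Section~\ref{sect:gen} contains background on twists, on subgroups of order $3$, and on norm equations. In Section~\ref{sect:brauer}, we describe the Brauer group in terms of the fixed curve and deduce the necessity of the conditions in Theorem~\ref{thm:main}. We extend isogenies to maps of surfaces in Section~\ref{sect:isog}, and prove the rationality of the torsor in Section~\ref{sect:torsor}. The proof of Theorem~\ref{thm:main} is completed in Section~\ref{sect:stable}, and examples follow in Section~\ref{sect:exam}.

\section{Generalities}
\label{sect:gen}

We fix a primitive cube root of unity $\zeta\in k$ and a group $G=\langle g\rangle$ of order $3$. Results quoted over $\mathbb C$ are applied over $k$ by the Lefschetz principle. For purity, residues, and birational invariance of Brauer groups, we refer to \cite{CTSk}.

\subsection{Actions and twists}
By a {\em $G$-surface} we mean a smooth projective rational surface with a faithful regular action of $G$. Every element of order $3$ in $\Cr_2$ is realized by the action of $g$ on a $G$-surface. The elements given by $X$ and $X'$ are conjugate in $\Cr_{2+m}$ if and only if
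$$
X\times\bP^m\sim_G X'\times\bP^m,
$$
where $\sim_G$ denotes equivariant birationality and the action on $\bP^m$ is trivial.

Let $a$ be a variable, and put
$$
F:=k(a),\qquad L:=F(\theta),\qquad \theta^3=a.
$$
Let $\sigma$ be the generator of $\Gal(L/F)$ with $\theta^\sigma=\zeta\theta$, and let $G$ act on $\Spec(L)$ by $g^*=\sigma$. The {\em twist} of a $G$-surface $X$ is the smooth projective $F$-surface
$$
\tX:=(X\times_k\Spec(L))/G.
$$
Equivariant rational maps induce rational maps of twists. A curve $C\subset X$ fixed pointwise by $G$ gives a curve $C_F:=C\times_k\Spec(F)$ in $\tX$.

\begin{lemm}
\label{lem:twist}
If $\tX\times\bP^m$ and $\tX'\times\bP^m$ are birational over $F$, then
$$
X\times\bP^{m+1}\sim_G X'\times\bP^{m+1}.
$$
\end{lemm}

\begin{proof}
Extension of scalars to $L$ gives a $G$-equivariant isomorphism
$$
k(X\times\bP^m)(\theta)\cong k(X'\times\bP^m)(\theta).
$$
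By Kummer theory, there is an $h\in k(X)^\times$ with $g^*h=\zeta h$. On the left, we may therefore replace $\theta$ by the invariant variable $\theta/h$. The same applies on the right.
\end{proof}

\subsection{Subgroups of order three}
\label{sect:class}
By \cite[Thms.\ E and F]{dF}, see also \cite{BB}, every $G$-surface is equivariantly birational to one of the following:
\begin{itemize}
\item[$(\mathbf 0)$] $\bP^2$, with a linear action,
\item[$(\mathbf 1)$] a smooth cubic surface $w^3=f(x_0,x_1,x_2)$ in $\bP^3$,
\item[$(\mathbf 2)$] a surface $w^3=f(y,t_0,t_1)$ in $\bP(2,3,1,1)$, where $f=y^2-f_6(t_0,t_1)$ and $f_6$ is a binary sextic with distinct roots.
\end{itemize}
The subgroups of type $(\mathbf 0)$ form a single conjugacy class. In types $(\mathbf 1)$ and $(\mathbf 2)$, the group acts by scaling $w$. The fixed locus consists of the curve $C=\{w=0\}$, of genus $1$, respectively $2$, and at most one further point. The isomorphism class of $C$ determines the subgroup up to conjugacy.

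Suppose that a $G$-surface has a fixed elliptic curve $E$, with local equation $w$. The {\em weight} is the element $\eps\in(\bZ/3)^\times=\{1,2\}$ such that $g^*w/w$ restricts to $\zeta^\eps$ on $E$. We write
$$
X_E^\eps
$$
for the surface of type $(\mathbf 1)$ with fixed curve $E$ and weight $\eps$. A birational map of smooth projective surfaces is an isomorphism at the generic point of any nonrational curve. So the classification gives:
\begin{equation}
\label{eqn:recognize}
\text{$X$ has fixed curve $E$ and weight $\eps$}
\quad\Longrightarrow\quad X\sim_G X_E^\eps.
\end{equation}

\subsection{Norm equations}
\label{sect:norm}
Let $K/F$ be a field extension in which $F$ is algebraically closed. Then $KL:=K\otimes_FL$ is a cyclic cubic extension of $K$, with norm $\N$ and trace $\Tr$. Put $z^\#:=z^\sigma z^{\sigma^2}$, so that
\begin{equation}
\label{eqn:expand}
\N(z+b)=\N(z)+\Tr(z^\#b)+\Tr(zb^\#)+\N(b),\qquad z^{\#\#}=\N(z)z.
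\end{equation}
We let $R\cong\bA^3_F$ be the Weil restriction of $\bA^1_L$; thus $R(K)=KL$.

The cyclic algebras $(a,h)$, for $h\in K^\times$, define an injective homomorphism $K^\times/\N((KL)^\times)\to\Br(K)$. For $\alpha=(a,h)$, we denote by $K(\alpha)$ the function field of the surface
$$
\N(z)=h
$$
in $R_K$, and we put $K(\alpha_1,\alpha_2):=K(\alpha_1)(\alpha_2)$. We use two facts:
\begin{itemize}
\item[(N1)] Up to $K$-isomorphism, $K(\alpha)$ depends only on $\pm\alpha$. If $\alpha_1,\alpha_2$ are independent, then $K(\alpha_1,\alpha_2)$ depends only on the subgroup they generate.
\item[(N2)] The kernel of $\Br(K)\to\Br(K(\alpha))$ is generated by $\alpha$.
\end{itemize}
The first follows by scaling the variables and making monomial substitutions, since $\mathrm{GL}_2(\bZ)$ surjects onto $\mathrm{GL}_2(\bZ/3)$. The second is Amitsur's theorem \cite[Thm.\ 5.4.1]{GS}, as the surface $\N(z)=h$ is birational to the Severi--Brauer surface of $\alpha$.

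\section{The Brauer group and the fixed curve}
\label{sect:brauer}

Kresch and Tschinkel \cite{KT} identified $\rH^1(G,\Pic(X))$, for cyclic $G$, with the Brauer group of the quotient stack, and described its elements by their residues along fixed curves. We need a version of this description for the twist, with explicit representatives, which is functorial for rational maps.

Let $X$ be of type $(\mathbf 1)$ or $(\mathbf 2)$, with fixed curve $C$ of genus $\mathsf g$ and with $g^*w=\zeta^\eps w$. Then $\tX$ is given by
$$
a^\eps w^3=f.
$$
The field $F$ is $C_1$; in particular, $\Br(F)=0$. The Hochschild--Serre spectral sequence and \eqref{eqn:BP} yield
\begin{equation}
\label{eqn:order}
\Br(\tX)\cong\rH^1(G,\Pic(X))\cong(\bZ/3)^{2\mathsf g}.
\end{equation}
Restriction to the generic point $\Spec(k(C)(a))$ of $C_F$, followed by the residue at $a=0$, gives a homomorphism
$$
\partial_X\colon\Br(\tX)\to k(C)^\times/k(C)^{\times3}.
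$$
We normalize the residue so that it sends $(a,h)$ to $h$, for $h\in k(C)^\times$. The target contains $\Pic(C)[3]$, as the group of classes of functions whose divisor is divisible by $3$.

\begin{prop}
\label{prop:brauer}
The map $\partial_X$ is an isomorphism onto $\Pic(C)[3]$. In type $(\mathbf 1)$, the nonzero elements of $\Br(\tX)$ are the classes $(a,l/l_0)$, where $l$ and $l_0$ are linear forms defining distinct inflectional tangents of $C\subset\bP^2$.
\end{prop}

\begin{proof}
By \eqref{eqn:order}, it suffices to lift each nonzero $D\in\Pic(C)[3]$ to $\Br(\tX)$.

In type $(\mathbf 1)$, the class $D$ is a difference of two inflection points. Let $l$ and $l_0$ define the tangent lines at these points. On each of these lines, $f$ is the cube of a linear form.

In type $(\mathbf 2)$, write $D=P_1+P_2-K_C$. The space $\rH^0(C,3K_C)$ is spanned by $y$ and the cubic forms in $t_0,t_1$. So $3(P_1+P_2)$ is cut out by a form $l=cy-q(t_0,t_1)$. If $c=0$, then $D$ is invariant under the hyperelliptic involution, and $2D=0$, which is impossible. So we may take $c=1$. The sextic $q^2-f_6$ is the norm of $l$ under $C\to\bP^1$, and hence is the cube of a quadratic form. Thus $f$ is again a cube on $\{l=0\}$. We put $l_0:=t_0^3$.

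In both cases, $l/l_0$ restricts on $C$ to a function representing $D$. Consider a prime divisor of $\tX$ along which the order of $l/l_0$ is prime to $3$. On this divisor we have $a^\eps w^3=m^3$, for a form $m$, and $w$ does not vanish identically. So $a$ is a cube in its function field. It follows that $(a,l/l_0)$ has no residues on $\tX$. It lies in $\Br(\tX)$, by purity, and maps to $D$.
\end{proof}

Let $X'$ be another surface of type $(\mathbf 1)$ or $(\mathbf 2)$, with fixed curve $C'$. An equivariant rational map $\psi\colon X\dashrightarrow X'$, dominant or not, is defined outside a finite set. By purity, it induces
$$
\psi^*\colon\Br(\tX')\to\Br(\tX).
$$
Since $\psi$ preserves fixed loci, it either contracts $C$ or induces a finite morphism $\varphi\colon C\to C'$.

\begin{lemm}
\label{lem:funct}
In the first case, $\psi^*=0$. In the second case,
$$
\partial_X\circ\psi^*=\varphi^*\circ\partial_{X'}.
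$$
\end{lemm}

\begin{proof}
In the first case, the generic point of $C_F$ maps to an $F$-point of $\tX'$. We conclude by $\Br(F)=0$ and the injectivity of $\partial_X$. In the second case, the map $C_F\to C'_F$ is the base change of $\varphi$. The extension $k(C)(a)/k(C')(a)$ is unramified at $a=0$, so it commutes with residues.
\end{proof}

\begin{coro}
\label{cor:necessary}
Let $X$ and $X'$ be surfaces from the list in Section~\ref{sect:class}, with $X\times\bP^m\sim_GX'\times\bP^m$. Then they have the same type. In type $(\mathbf 1)$, the fixed curves are related by an isogeny of degree prime to $3$. In type $(\mathbf 2)$, they are isomorphic.
\end{coro}

\begin{proof}
Let $\Psi$ be the given birational map. Choose $t\in\bP^m(k)$ such that $\Psi$ is defined at the generic point of $X\times\{t\}$, and let $\psi\colon X\dashrightarrow X'$ be the first component of $\Psi(\,\cdot\,,t)$. Then $\psi^*$ is the composite of isomorphisms
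$$
\Br(\tX')\cong\Br(\tX'\times\bP^m)\cong\Br(\tX\times\bP^m)\cong\Br(\tX).
$$
The Brauer group vanishes in type $(\mathbf 0)$, so the types agree, by \eqref{eqn:order}.

In types $(\mathbf 1)$ and $(\mathbf 2)$, Proposition~\ref{prop:brauer} and Lemma~\ref{lem:funct} give a finite morphism $\varphi\colon C\to C'$ such that $\varphi^*$ is bijective on $3$-torsion. In genus $1$, this says that $\deg(\varphi)$ is prime to $3$. In genus $2$, the Hurwitz formula gives $\deg(\varphi)=1$.
\end{proof}

\section{Extending isogenies}
\label{sect:isog}

For $G$-surfaces $X$ and $X'$ with fixed elliptic curves $E$ and $E'$, we write
$$
X\rightsquigarrow X'
$$
if there is a dominant equivariant rational map $X\dashrightarrow X'$ that induces a finite morphism $E\to E'$ of degree prime to $3$. This relation is transitive, and depends only on the equivariant birational classes of the surfaces.

Our first construction maps a Halphen surface to its Jacobian. The geometry is classical, see, e.g., \cite[Sect.\ 2]{CD}. We go through it in order to keep track of the action and of the fixed curve.

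\begin{lemm}
\label{lem:halphen}
Let $E'\to E$ be an isogeny of prime degree $n\ne3$. Then
$$
X_E^\eps\rightsquigarrow X_{E'}^{n\eps}.
$$
\end{lemm}

\begin{proof}
Let $\cN$ generate the kernel of $\Pic^0(E)\to\Pic^0(E')$. Choose distinct points $p_1,p_2,p_3\in E$ with
$$
\cO_E(1)(-p_1-p_2-p_3)\cong\cN,
$$
and let $Y$ be the blow-up of $X_E^\eps$ at these points. The action lifts to $Y$. The strict transform of $E$, which we also denote by $E$, is an anticanonical curve with normal bundle $\cN$. The exceptional curve $Z$ over $p_1$ is $G$-invariant, and $Z\cdot E=1$.

We have $\rH^1(Y,\cO_Y)=0$, and $\cN^{i}$ has no cohomology for $0<i<n$. The exact sequences
$$
0\to\cO_Y((i-1)E)\to\cO_Y(iE)\to\cN^{i}\to0
$$
show that $\rH^0(Y,\cO_Y(nE))$ has dimension $2$ and surjects onto $\rH^0(E,\cO_E)$. So $|nE|$ is a pencil without base points, and it defines a morphism $t\colon Y\to\bP^1$ with fiber $nE$ over $0$. The fibers are connected, since the pencil is complete and $Y$ is rational. They have genus $1$, by adjunction. We choose the coordinate $t$ to be an eigenfunction of $g$. It vanishes to order $n$ along $E$, and thus
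$$
g^*t=\zeta^{n\eps}t.
$$

Let $U\subset\bA^1$ be a $G$-invariant neighborhood of $0$ such that $t$ is smooth over $U\setminus\{0\}$. Let $U'\to U$ be the cover $s^n=t$, and $Y'$ the normalization of $Y_U\times_UU'$. Locally on $Y_U$, the function $t$ is a unit times an $n$th power. So $Y'\to Y_U$ is an \'etale $\mu_n$-cover, and $Y'\to U'$ is smooth and proper. The fiber over $s=0$ is an \'etale $\mu_n$-cover of $E$. Its normal bundle is trivial, and is the pullback of $\cN$. This fiber is therefore isomorphic to $E'$, with $\mu_n$ acting by translations.

Consider the elliptic scheme $J':=\Pic^0(Y'/U')$. The group $\mu_n$ acts trivially on its fiber over $s=0$, and freely elsewhere. Hence
$$
J:=J'/\mu_n
$$
is smooth over $U$, with fiber $\Pic^0(E')\cong E'$ over $t=0$. The preimage $Z'\subset Y'$ of $Z$ has degree $n$ over $U'$. The surjective morphism
$$
Y'\to J',\qquad p\mapsto[\,np-Z'_{s(p)}\,],
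$$
is $\mu_n$-equivariant, and descends to $\psi\colon Y_U\to J$. On the fibers over $0$, the composite
$$
E'\longrightarrow E\stackrel{\psi}{\longrightarrow}E'
$$
is multiplication by $n$, up to translation. So $\psi|_E$ has degree $n$.

The action of $G$ lifts to $Y'$ by $g^*s=\zeta^\eps s$, and it commutes with $\mu_n$. We obtain an action on $J$ for which $\psi$ is equivariant. The fiber $\psi(E)\cong E'$ is fixed pointwise. Its local equation is $t$, so the weight is $n\eps$. The surface $J$ is unirational, hence rational. We conclude by applying \eqref{eqn:recognize} to a smooth equivariant compactification of $J$.
\end{proof}

The second construction leaves the weight unchanged. It uses one of the actions of order $6$ in the classification \cite{Bl}.

\begin{lemm}
\label{lem:quotient}
For every elliptic curve $E$, there is an isogeny $E\to E''$ of degree $2$ such that $X_E^\eps\rightsquigarrow X_{E''}^\eps$.
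\end{lemm}

\begin{proof}
Present $E$ as $y^2=t^4+ct^2+1$, with $c\ne\pm2$, and consider the affine surface
$$
S\colon\quad w^3=y^2-t^4-ct^2-1,\qquad g^*w=\zeta^\eps w.
$$
The substitution $y=u+t^2$ turns the right side into a cubic polynomial, and identifies $S$ with an open subset of $X_E^\eps$. The involution
$$
\iota\colon(t,y,w)\mapsto(-t,-y,w)
$$
commutes with $G$ and has no fixed points on $\{w=0\}\subset S$. It preserves the differential $dt/y$, so it acts on $E$ as a translation of order $2$.

The quotient $S/\iota$ is unirational, hence rational, and $S\to S/\iota$ is \'etale along $\{w=0\}$. A smooth projective equivariant model of $S/\iota$ thus has fixed curve $E'':=E/\iota$ and weight $\eps$, and \eqref{eqn:recognize} applies.
\end{proof}

\begin{prop}
\label{prop:maps}
Let $E$ and $E'$ be related by an isogeny of degree prime to $3$. Put $X:=X_E^\eps$ and $X':=X_{E'}^{\eps'}$, with arbitrary $\eps$ and $\eps'$. There exist dominant equivariant rational maps
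$$
\psi\colon X\dashrightarrow X',\qquad\psi'\colon X'\dashrightarrow X,
$$
which induce mutually inverse isomorphisms between $\Br(\tX)$ and $\Br(\tX')$.
\end{prop}

\begin{proof}
Lemmas~\ref{lem:quotient} and~\ref{lem:halphen} give
$$
X_E^\eps\rightsquigarrow X_{E''}^\eps\rightsquigarrow X_E^{2\eps},
$$
so we are free to change the weight. Factor an isogeny $E'\to E$ of degree prime to $3$ into isogenies of prime degree. Lemma~\ref{lem:halphen} then gives $X\rightsquigarrow X'$, and by symmetry, $X'\rightsquigarrow X$.

The corresponding maps $\psi$ and $\psi'$ induce isomorphisms of Brauer groups, by Proposition~\ref{prop:brauer} and Lemma~\ref{lem:funct}. The automorphism $(\psi'\circ\psi)^*$ of the finite group $\Br(\tX)$ has finite order $d$, and we replace $\psi'$ by $(\psi'\circ\psi)^{d-1}\circ\psi'$.
\end{proof}

\section{Splitting the Brauer group}
\label{sect:torsor}

In this section, $X=X_E^\eps$. We prove:

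\begin{theo}
\label{thm:torsor}
Let $\alpha,\beta$ be a basis of $\Br(\tX)\cong(\bZ/3)^2$. Then the field $F(\tX)(\alpha,\beta)$ is purely transcendental over $F$, of transcendence degree $6$.
\end{theo}

The field $F(\tX)(\alpha)$ turns out to be the function field of the fiber square of a family of curves of genus $1$. We show that this field becomes rational after splitting one more cyclic algebra, and then recognize that algebra as $\pm\beta$.

\subsection{Equations}
Choosing a point of order $3$ on $E$, we may write
$$
E\colon\quad u^2+\lambda xu+u=x^3,\qquad\lambda\in k,\quad\lambda^3\ne27.
$$
Put $\vartheta:=\theta^\eps$. An affine open subset of $\tX$ is given by
\begin{equation}
\label{eqn:X}
u^2+\eta u=\N(\xi),\qquad\text{where}\quad\xi:=x+\vartheta w,\quad\eta:=\lambda x+1.
\end{equation}
The line $u=0$ and the line at infinity are inflectional tangents of $E$. By Proposition~\ref{prop:brauer} and (N1), we may assume that
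$$
\alpha=(a,u).
$$

We introduce the following functions of $z\in R$:
$$
\Phi_0(z):=\N(z)+1,\qquad\Phi_1(z):=\Tr(z)+\lambda,\qquad\Phi_2(z):=\Tr(\vartheta z).
$$
Let $\Omega\subset\bA^3_{x,w,u}\times R$ be defined by \eqref{eqn:X}, the condition $\Phi_1\ne0$, and the equation
\begin{equation}
\label{eqn:D}
\Phi_0+x\Phi_1+w\Phi_2=\N(z)+\Tr(\xi z)+\eta=0.
\end{equation}
Over $L$, we use the conjugates $z_1,z_2,z_3$ of $z$ as coordinates on $R$, and we write $\vartheta_i$ and $\xi_i$ for the corresponding conjugates of $\vartheta$ and $\xi$. Then \eqref{eqn:D} reads
\begin{equation}
\label{eqn:PQ}
z_3P+Q=0,\qquad P:=z_1z_2+\xi_3,\quad Q:=\xi_1z_1+\xi_2z_2+\eta.
\end{equation}

\subsection{Two fibrations}

\begin{lemm}
\label{lem:first}
The generic fiber of $\Omega\to\tX$ is geometrically integral, with function field $F(\tX)(\alpha)$.
\end{lemm}

\begin{proof}
Geometric integrality follows from \eqref{eqn:PQ}, since $P$ and $Q$ are coprime. Put $v:=-\eta-u$, so that $u\ne v$ and $uv=-\N(\xi)$. By \eqref{eqn:expand}, we have
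\begin{align*}
&u\N(z+\xi^\#/u)-v\N(z+\xi^\#/v)\\
&\qquad=(u-v)\N(z)+\Big(\frac1u-\frac1v\Big)\N(\xi)\Tr(\xi z)+\Big(\frac1{u^2}-\frac1{v^2}\Big)\N(\xi)^2\\
&\qquad=(u-v)\big(\N(z)+\Tr(\xi z)+\eta\big).
\end{align*}
The fractional linear substitution
$$
\nu:=\frac{z+\xi^\#/u}{z+\xi^\#/v}
$$
thus maps the generic fiber birationally to the surface
$$
\N(\nu)=v/u=\N(-\xi/u)\cdot u.
$$
The claim follows from (N1).
\end{proof}

Next, we consider the morphism
$$
\pi\colon\Omega\to\bA^2_{r,s},\qquad r=\Phi_2/\Phi_1,\quad s=\Phi_0/\Phi_1.
$$
In these terms, \eqref{eqn:D} becomes $x=-s-rw$. Over $K:=F(r,s)$, we define two affine curves:
\begin{align*}
B&\colon\quad u^2+\eta u=\N(\xi),\quad x=-s-rw,\\
\Gamma&\colon\quad\Phi_0=s\Phi_1,\quad\Phi_2=r\Phi_1.
\end{align*}
The generic fiber of $\pi$ is the open subset $\{\Phi_1\ne0\}$ of $B\times_K\Gamma$. The following lemma is a twisted instance of the relation between $2\times2\times2\times2$ tensors and curves of genus $1$, cf.\ \cite{BH}.

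\begin{lemm}
\label{lem:second}
The curves $B$ and $\Gamma$ are geometrically integral, of geometric genus $1$, and $B\times_K\Gamma$ is birational over $K$ to $\Gamma\times_K\Gamma$.
\end{lemm}

\begin{proof}
The curve $B$ has the Weierstrass equation
$$
(u+\eta/2)^2=c_3w^3+c_2w^2+c_1w+c_0,
$$
where $c_3=a^\eps-r^3$ is transcendental over $k(r,s)$, while $c_0,c_1,c_2\in k(r,s)$. The coefficients
$$
c_0=\tfrac14(1-\lambda s)^2-s^3,\qquad c_1=-\tfrac12\lambda r(1-\lambda s)-3rs^2
$$
are nonzero. As a polynomial in $c_3$, the discriminant of the cubic has leading term $-27c_0^2c_3^2$, so it is nonzero. Likewise, $c_2^2-3c_1c_3\ne0$. Thus the projective closure $\overline B$ is an elliptic curve over $K$, with $j(\overline B)\ne0$.

We claim that $\Gamma$ is birational to $B$ over $KL$. Substitute $x=-s-rw$ in \eqref{eqn:PQ}, and write
$$
P=P_0+wP_1,\qquad Q=Q_0+wQ_1,\qquad P_i,Q_i\in KL[z_1,z_2].
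$$
Here, $P_1=\vartheta_3-r$ is a nonzero constant. Since
$$
(\Phi_0-s\Phi_1)+w(\Phi_2-r\Phi_1)=z_3P+Q,
$$
the curve $\Gamma_{KL}$ is given by $z_3P_0+Q_0=z_3P_1+Q_1=0$. Let
$$
\Delta:=\{P=Q=0\}\subset\bA^3_{w,z_1,z_2}.
$$
Eliminating $z_3$, respectively $w$, we see that $\Gamma_{KL}$ and $\Delta$ are both isomorphic to the plane curve $P_0Q_1=P_1Q_0$.

Setting $u=\xi_1z_1$ defines a morphism $\Delta\to B_{KL}$. It is an isomorphism where $\xi_1\xi_2\ne0$, with inverse
$$
z_1=u/\xi_1,\qquad z_2=-(u+\eta)/\xi_2.
$$
The polynomials $\xi_i=(\vartheta_i-r)w-s$ have distinct zeros. At the zero of $\xi_1$, the equation $Q=0$ determines $z_2$, and then $z_1z_2=-\xi_3\ne0$ has at most one solution. The same holds at the zero of $\xi_2$, with $z_1$ and $z_2$ exchanged. So only finitely many points of the plane curve $\Delta$ satisfy $\xi_1\xi_2=0$. It follows that $\Delta$ is geometrically integral, and the claim is proved.

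Let $\overline\Gamma$ be the smooth projective model of $\Gamma$. Its Jacobian is a $KL/K$-form of the elliptic curve $\overline B$. Such forms are classified by
$$
\rH^1(\Gal(KL/K),\Aut(\overline B_{KL})).
$$
This group vanishes, because $j(\overline B)\ne0$ implies that $\Aut(\overline B_{KL})$ has order $2$ or $4$. So $\overline\Gamma$ is a torsor under $\overline B$, and $\overline B\times_K\overline\Gamma\cong\overline\Gamma\times_K\overline\Gamma$.
\end{proof}

The function $\Phi_1$ is nonconstant on $\Gamma$. Otherwise, $\Phi_2$ would also be constant, and $\Gamma$ would be a line. In particular, the generic fiber of $\pi$ is nonempty and integral.

Solving \eqref{eqn:D} for $x$ presents $\Omega$ as a finite flat double cover of $\bA^1_w\times\{\Phi_1\ne0\}$. So every irreducible component of $\Omega$ dominates $\bA^2_{r,s}$, and $\Omega$ is irreducible. Lemmas~\ref{lem:first} and~\ref{lem:second} thus compute the same function field, and we obtain an $F$-isomorphism
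\begin{equation}
\label{eqn:M}
F(\tX)(\alpha)\cong M,\qquad M:=K(\Gamma\times_K\Gamma).
\end{equation}

\subsection{Reduction to a quadric}
The last substitution in the following proof is the classical one for cubic surfaces with three conjugate nodes, cf.\ \cite{CTSal}.

\begin{lemm}
\label{lem:quadric}
There is an $n\in M^\times$ such that the function field $M'$ of the surface $\N(y)=n$ over $M$ is purely transcendental over $F$.
\end{lemm}

\begin{proof}
Let $z,z'\in ML$ be the points of $\Gamma(M)$ given by the two projections. Their coordinates generate $M$ over $F$. Put
$$
n:=\Phi_1(z')/\Phi_1(z).
$$
Since $\Phi_1$ is nonconstant on $\Gamma$, we have $n\ne0,1$. By the equations of $\Gamma$,
\begin{equation}
\label{eqn:prop}
\Phi_i(z')=n\Phi_i(z),\qquad i=0,1,2.
\end{equation}
Define $\kappa,e\in ML$ by
$$
z=\kappa+e,\qquad z'=\kappa+ne.
$$
Then $e\ne0$ and $\kappa=(z'-nz)/(1-n)$. As $\Phi_1$ and $\Phi_2$ are affine-linear, \eqref{eqn:prop} gives $\Phi_1(\kappa)=\Phi_2(\kappa)=0$, that is,
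$$
\kappa=-\lambda/3+\tau\vartheta,\qquad\text{for some }\tau\in M.
$$
We expand \eqref{eqn:prop} for $i=0$, using \eqref{eqn:expand}, and divide by $1-n$:
\begin{equation}
\label{eqn:kappa}
\N(\kappa)+1=n\Tr(\kappa e^\#)+n(1+n)\N(e).
\end{equation}

The left side of \eqref{eqn:kappa} is a norm. Indeed, choose $\lambda'\in k^\times$ with $\lambda'^3=1-\lambda^3/27$, and put $\kappa':=\lambda'+\tau\vartheta$. Then $\kappa'\ne0$ and $\N(\kappa')=\N(\kappa)+1$. Set
$$
\gamma:=\kappa/\kappa',\qquad b:=\kappa'/e.
$$
Note that $\gamma$ depends only on $\tau$, and that $\N(\gamma)\ne1$. After division by $\N(e)$, equation \eqref{eqn:kappa} becomes
\begin{equation}
\label{eqn:b}
\N(b)=n\big(1+n+\Tr(\gamma b)\big).
\end{equation}
The field $M$ is generated over $F$ by $\tau$, $n$, and the coordinates of $b$.

Now let $y\in M'L$ be the generic solution of $\N(y)=n$, and define $y'\in M'L$ by $b=y\,y'^{\,\sigma}$. Then \eqref{eqn:b} reads
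\begin{equation}
\label{eqn:y}
\N(y')=1+\N(y)+\Tr(\gamma\,y\,y'^{\,\sigma}).
\end{equation}
As $y\ne-1$, we may write
$$
y=(1-\rho)/\rho,\qquad y'=\delta/\rho,\qquad\text{with }\rho,\delta\in M'L.
$$
The field $M'$ is generated over $F$ by $\tau$ and the coordinates of $\delta$ and $\rho$. We multiply \eqref{eqn:y} by $\N(\rho)$ and use the identity
$$
\N(\rho)+\N(1-\rho)=1-\Tr\big((1-\rho)\rho^{\sigma^2}\big).
$$
The result is
\begin{equation}
\label{eqn:quadric}
\Tr\big(c\,(1-\rho)\rho^{\sigma^2}\big)=\N(\delta)-1,\qquad\text{where }c:=\gamma\delta^\sigma-1.
\end{equation}
Here $c\ne0$, since $c=0$ would give $\N(\delta)=1$ and then $\N(\gamma)=1$.

Let $F_1\subset M'$ be the subfield generated over $F$ by $\tau$ and the three coordinates of $\delta$. We view \eqref{eqn:quadric} as an equation of degree $2$ in the coordinates of $\rho$, over $F_1$. Up to sign, its quadratic part is the ternary form
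$$
\Tr(c\,\rho\,\rho^{\sigma^2})=\N(\rho)\Tr(c/\rho^\sigma).
$$
Over $F_1L$, this is a linear combination of $\rho_1\rho_2$, $\rho_1\rho_3$, $\rho_2\rho_3$ whose coefficients are the conjugates of $c$. So it is nondegenerate. It is isotropic over $F_1$, as it vanishes for $\rho^\sigma=c/\vartheta$. Hence \eqref{eqn:quadric} defines a geometrically integral quadric surface with a smooth $F_1$-point at infinity, and this surface is rational over $F_1$.

The field $M'$ has transcendence degree $6$ over $F$, and it is the residue field of a point of this quadric. So the four generators of $F_1$ are algebraically independent over $F$, and $M'$ is the function field of the quadric. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torsor}]
We identify $M$ with $F(\tX)(\alpha)$, by \eqref{eqn:M}. The image $\beta_M$ of $\beta$ in $\Br(M)$ is nonzero, by (N2).

The class $\beta$ is unramified over $F$, and so is its image in $\Br(M')$. Since $M'$ is purely transcendental over $F$, its unramified Brauer group is $\Br(F)=0$. Thus $\beta_M$ vanishes in $\Br(M')$, and (N2) gives
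$$
\beta_M=\pm(a,n).
$$
By (N1), we have $F(\tX)(\alpha,\beta)=M(\beta_M)\cong M'$.
\end{proof}

\section{Stable birationality}
\label{sect:stable}

For general points $p_1,p_2$ of a cubic surface, let $p_1\circ p_2$ be the third point of the surface on the line through $p_1$ and $p_2$. The compatibility of this composition with Brauer classes is due to Manin \cite{Man}. We include the proof in our case.

\begin{lemm}
\label{lem:chord}
Let $X=X_E^\eps$. Let $p_1,p_2$ be the two tautological points of $\tX$ over $F(\tX\times\tX)$, and $p_3:=p_1\circ p_2$. For all $\beta\in\Br(\tX)$, we have
$$
\beta(p_1)+\beta(p_2)+\beta(p_3)=0.
$$
\end{lemm}

\begin{proof}
By Proposition~\ref{prop:brauer}, we may assume that $\beta=(a,l/l_0)$, with $l,l_0$ defining inflectional tangents. Parametrize the line through the $p_i$ linearly, by a general affine coordinate $t$, and let $t_i$ be the coordinate of $p_i$. On this line,
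$$
\Theta:=a^\eps w^3-f=c\prod_{i=1}^3(t-t_i),\qquad l=c'(t-t'),\qquad l_0=c'_0(t-t'_0).
$$
Therefore,
$$
\prod_{i=1}^3\frac{l(p_i)}{l_0(p_i)}=\Big(\frac{c'}{c'_0}\Big)^3\,\frac{\Theta(t')}{\Theta(t'_0)}.
$$
On the plane $l=0$ we have $f=m^3$, for a linear form $m$, and thus $\Theta=\N(\theta^\eps w-m)$. So $\Theta(t')$ is a norm, and the same holds for $\Theta(t'_0)$. Cubes are norms as well, and the lemma follows.
\end{proof}

\begin{theo}
\label{thm:twists}
Let $E$ and $E'$ be related by an isogeny of degree prime to $3$. Put $X:=X_E^\eps$ and $X':=X_{E'}^{\eps'}$, with arbitrary $\eps$ and $\eps'$. Then $\tX\times\bP^6$ and $\tX'\times\bP^6$ are birational over $F$.
\end{theo}

\begin{proof}
Let $\psi$ and $\psi'$ be as in Proposition~\ref{prop:maps}. Choose a basis $\alpha_1,\alpha_2$ of $\Br(\tX)$, and put $\alpha'_i:=\psi'^*\alpha_i$. Then $\alpha'_1,\alpha'_2$ is a basis of $\Br(\tX')$, and $\psi^*\alpha'_i=\alpha_i$. We regard all four classes as elements of the Brauer group of $K:=F(\tX\times\tX')$, and consider the field
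$$
W:=K(\alpha_1+\alpha'_1,\,\alpha_2+\alpha'_2).
$$

Since $\psi'$ is dominant, the formula
$$
(p,p')\mapsto(p\circ\psi'(p'),\,p')
$$
defines a birational involution of $\tX\times\tX'$. We pull back the identity of Lemma~\ref{lem:chord} along $\mathrm{id}\times\psi'$. This shows that the involution takes $\alpha_i$ to $-(\alpha_i+\alpha'_i)$, for $i=1,2$. By (N1), we obtain an $F$-isomorphism
$$
W\cong K(\alpha_1,\alpha_2).
$$
The field on the right is the function field of $T\times\tX'$, where $T$ is a model of $F(\tX)(\alpha_1,\alpha_2)$. By Theorem~\ref{thm:torsor},
$$
W\cong F(\tX'\times\bP^6).
$$
Exchanging the roles of $X$ and $X'$, and using $\psi$ in place of $\psi'$, we find that $W\cong F(\tX\times\bP^6)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that the subgroups are stably conjugate. After a suitable choice of generators, they are realized on surfaces $X$ and $X'$ from Section~\ref{sect:class}, with $X\times\bP^m\sim_GX'\times\bP^m$ for some $m$. By Corollary~\ref{cor:necessary} and the classification, (i) holds in types $(\mathbf 0)$ and $(\mathbf 2)$, and (ii) holds in type $(\mathbf 1)$.

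Conversely, conjugate subgroups are stably conjugate. In case (ii), arbitrary generators of the two subgroups are realized by the action of $g$ on surfaces $X_E^\eps$ and $X_{E'}^{\eps'}$. Theorem~\ref{thm:twists} and Lemma~\ref{lem:twist} give
$$
X_E^\eps\times\bP^7\sim_GX_{E'}^{\eps'}\times\bP^7,
$$
so the generators are conjugate in $\Cr_9$.
\end{proof}

\begin{rema}
For fixed curves of genus $1$, the theorem classifies elements as well as subgroups. In genus $2$ it classifies subgroups only: we do not decide whether a generator is stably conjugate to its inverse.
\end{rema}

\section{Examples}
\label{sect:exam}

\subsection{Cyclic cubic surfaces}
In characteristic zero, the elliptic curves related to a given one by isogenies of $2$-power degree fall into infinitely many isomorphism classes. So every stable conjugacy class of type $(\mathbf 1)$ is a union of countably infinitely many conjugacy classes. None of these groups is stably linearizable, by \eqref{eqn:BP}.

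\begin{exam}
The curves $y^2=x^3+1$ and $y^2=x^3-15x+22$ are $2$-isogenous, with $j$-invariants $0$ and $54000$. The automorphisms $w\mapsto\zeta w$ of
$$
w^3=y^2-x^3-1\qquad\text{and}\qquad w^3=y^2-x^3+15x-22
$$
are conjugate in $\Cr_9$, but not in $\Cr_2$. Each is also conjugate to its own inverse in $\Cr_9$. This fails in $\Cr_2$, since inversion changes the weight.
\end{exam}

The pair $(E,\eps)$ is the datum of the incompressible divisorial symbol of $X_E^\eps$ in the equivariant Burnside group, see \cite{KT-Burn} and \cite[Sect.\ 6]{KT}. By Theorem~\ref{thm:main}, stabilization erases $\eps$, and retains $E$ exactly up to isogenies of degree prime to $3$.

\subsection{Cubic hypersurfaces}
Let $h(y_0,\dots,y_m)$, with $m\ge1$, be a nonsingular cubic form. For a nonsingular ternary cubic form $f$, consider the smooth hypersurface
$$
V_f\colon\quad f(x_0,x_1,x_2)=h(y_0,\dots,y_m)
$$
in $\bP^{m+3}$.

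\begin{coro}
\label{cor:cubics}
If the plane curves $f=0$ and $f'=0$ are related by an isogeny of degree prime to $3$, then $V_f\times\bP^6$ and $V_{f'}\times\bP^6$ are birational.
\end{coro}

\begin{proof}
Let $E$ be the curve $f=0$. The generic fiber of the projection $V_f\dashrightarrow\bP^m$ is birational to the cubic surface
$$
h(1,y_1,\dots,y_m)\,w^3=f.
$$
This is the base change of the twist of $X^1_E$ along the embedding $F\to k(\bP^m)$ with $a\mapsto h(1,y_1,\dots,y_m)$. The same holds for $f'$, and we apply Theorem~\ref{thm:twists}.
\end{proof}

\begin{exam}
Let $h=y_0^3+y_1^3$. The curve $f=0$ is the intersection of the threefold $V_f$ with two linear components of its Hessian hypersurface. So $V_f$ determines this curve up to finitely many possibilities. Birational smooth cubic threefolds are isomorphic, by \cite{CG}. Hence each $V_f$, and in particular the Fermat cubic threefold, is stably birational to infinitely many pairwise nonbirational smooth cubic threefolds.

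These threefolds are universally $\mathrm{CH}_0$-trivial \cite{CT}. We do not know whether they are stably rational, as are the cubics of \cite{TZ}. By Corollary~\ref{cor:cubics}, the answer depends only on the class of the curve $f=0$ under isogenies of degree prime to $3$.
\end{exam}

\end{document}
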